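\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fT}{\mathfrak T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hd}{\dot H^1}
\newcommand{\APS}{\mathrm{APS}}
\newcommand{\Vm}{V^{\mathrm m}}
\newcommand{\Um}{U_{\mathrm m}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
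\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\WZ}{WZ}
\DeclareMathOperator{\sfl}{sf}

\begin{document}

\title[An index theorem on asymptotically flat spacetimes]{An index theorem on asymptotically flat spacetimes with radiation and memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the massless Dirac operator, coupled to a gauge field, on four-dimensional asymptotically flat spacetimes which may carry gravitational and Yang--Mills radiation. With Atiyah--Patodi--Singer conditions at infinite times, we show that it is Fredholm if and only if $-1$ is not an eigenvalue of an explicit unitary operator on the celestial sphere, built from the memory of the gauge field. We then compute the index. Besides the Atiyah--Singer integral and the eta invariants of the initial and final geometries, the formula has two terms from null infinity: the helicity of the gauge radiation and an eta invariant of the memory. No smallness or non-trapping condition is needed. The proof constructs asymptotic energy operators and identifies their low energy limit with an exactly solvable self-similar model.
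\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and main result}
The Dirac operator of a Lorentzian manifold is hyperbolic, and yet it has an index theory. B\"ar--Strohmaier \cite{BS} showed that the Atiyah--Patodi--Singer (APS) formula holds between two compact Cauchy surfaces, and used it to derive the chiral anomaly \cite{BS2}. Shen--Wrochna \cite{SW} moved the boundary to infinite times. They kept the Cauchy surface compact, and asked for an index formula on perturbations of Minkowski space and other spatially non-compact spacetimes \cite[\S1.3]{SW}.

There are two obstacles. First, on an asymptotically Euclidean Cauchy surface the Dirac operator has spectrum $\R$, so the APS projections cut through the continuous spectrum. Second, physical fields radiate, and along the light cone they decay only like $|t|^{-1}$. The integrated anomaly then need not be an integer, even for dispersing Yang--Mills fields on Minkowski space \cite{Christ,FKS}. In this paper we prove an index theorem which allows for both effects.

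Let $\Sigma$ be a connected spin three-manifold, the union of a compact set and an end $\{x\in\R^3:|x|\ge1\}$. On $M=\R\times\Sigma$ we consider the metric
\[
g=-dt^2+h(t).
\]
A lapse function can be included by conformal invariance. Let $E\to M$ be the pull-back of a Hermitian bundle of rank $N$ over $\Sigma$, trivialized over the end, and let $\nabla^E$ be a unitary connection on $E$.

Let $r>0$ be a smooth function on $\Sigma$ equal to $|x|$ on the end, and put $\omega=x/|x|$ and $\rho=|t|+r$. Components and derivatives refer to Cartesian coordinates on the end and to finitely many charts elsewhere. We write $S^\mu$ for symbols of order $\mu$ in $x$. We write $S^\mu(\R)$ for symbols of order $\mu$ in a variable $u\in\R$, with values in smooth tensors on $\Sph$. Tensors on $\Sph$ are pulled back by $\omega$. We fix a smooth non-decreasing function $\vartheta$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$.

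\begin{hypothesis}\label{hyp}
The following holds for some $\delta>0$.
\begin{enumerate}
\item \emph{(Spacelike infinity.)} The coefficients of $h$, $h^{-1}$ and $\nabla^E$ are bounded on $M$ with all derivatives. On the end, $h(t)-dx^2$ is smooth in $t$ with values in $S^{-\delta}$, while $\partial_th$ and the connection form of $\nabla^E$ are smooth in $t$ with values in $S^{-1-\delta}$.
\item \emph{(Timelike infinity.)} There are metrics $h_\pm$ and unitary connections $\nabla^\pm$ on $\Sigma$, and smooth maps $m_\pm:\Sph\to U(N)$, with
\[
h_\pm-dx^2\in S^{-\delta},\qquad \nabla^\pm-d-m_\pm^{-1}dm_\pm\in S^{-1-\delta}.
\]
The twisted Dirac operators $A_\pm$ of $(h_\pm,\nabla^\pm)$ have no $L^2$ kernel.
\item \emph{(Null infinity.)} Let $u=|t|-r_*$, where $r_*$ is a function of $r$ with $r_*-r\in S^{1-\delta}$. There are symmetric two-tensors $C_\pm\in S^{1-\delta}(\R)$ and $\mathfrak u(N)$-valued one-forms $a_\pm\in\vartheta(u)m_\pm^{-1}dm_\pm+S^{-\delta}(\R)$ such that, for large $\pm t$,
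\[
\begin{aligned}
h&=h_\pm+h', & \nabla^E&=\nabla^\pm+a' &&\text{in } r\le|t|/2,\\
h&=dx^2+rC_\pm(u)+h',\quad & \nabla^E&=d+a_\pm(u)+a'\quad &&\text{in } r\ge|t|/2.
\end{aligned}
\]
In each region the remainders satisfy
\begin{gather*}
|h'|+\rho|\partial_th'|+r|\partial_xh'|+\rho|a'|\lesssim\rho^{-\delta},\\
|\partial_x\partial_{t,x}h'|+|\partial_xa'|\lesssim\rho^{-\delta}r^{-1}\big(r^{-1}+\jp u^{-1}\big).
\end{gather*}
\end{enumerate}
\end{hypothesis}

At fixed $u$, the radiation fields $rC_\pm$ and $a_\pm$ have size $r^{-1}$. The maps $m_\pm$ record the permanent change of gauge which the radiation leaves behind, known as its \emph{memory} \cite{PRS}.

\begin{remark}
The hypothesis allows a non-zero mass, logarithmic corrections to the light cones, gravitational memory and trapped null geodesics. No field equations are imposed. We do not treat $r^{-1}$ Coulomb tails of the gauge potential, or zero modes of $A_\pm$.
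\end{remark}

Let $A(t)$ be the twisted Dirac operator of $\{t\}\times\Sigma$, and let $D=\nabla_t+iA(t)$ be the chiral Dirac operator of $M$; conventions are in \S\ref{ss:setup}. Let $\cH$ be the space of $L^2$ spinors on $\Sigma$. For some $\epsilon>0$ put $\mathcal Y=\jp t^{-1/2-\epsilon}L^2(\R;\cH)$ and $\mathcal X=\{\psi\in C(\R;\cH):D\psi\in\mathcal Y\}$, with norm $\|\psi(0)\|+\|D\psi\|_{\mathcal Y}$. As in \cite{SW}, we define $D_\APS:\mathcal X_\APS\to\mathcal Y$ by restricting $D$ to those $\psi\in\mathcal X$ for which
\begin{equation}\label{eq:aps}
\lim_{t\to+\infty}\one_{[0,\infty)}(A(t))\psi(t)=0,\qquad
\lim_{t\to-\infty}\one_{(-\infty,0]}(A(t))\psi(t)=0 .
\end{equation}
Our $A(t)$ has the opposite sign to the one in \cite{SW}.

The index formula involves three kinds of boundary term. The first is the \emph{eta invariant} $\eta(A_\pm)$. To define it, we cut off the geometry at radius $L$, compactify $\Sigma$ conformally by a point, take the usual eta invariant, and let $L\to\infty$; see \S\ref{ss:sf}. The second is the \emph{helicity}
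\[
\Hel_\pm=-\frac1{8\pi^2}\int_\R\int_{\Sph}\tr(a_\pm\wedge\partial_ua_\pm)\,du .
\]

For the third, let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. On $L^2(\Sph;\C^2\otimes\C^N)$ consider the Dirac operator of the sphere and the chiral projections,
\[
\cD=1-i\sigma\cdot(x\times\nabla),\qquad \Pi_\pm=\tfrac12(1\pm\sigma\cdot\omega).
\]
The spectrum of $\cD$ is $\mathbb Z\setminus\{0\}$, and $F=\cD|\cD|^{-1}$ exchanges the spaces $\fh_\pm=\Ran\Pi_\pm$. With $\check m_-(\omega)=m_-(-\omega)$, we define unitary operators on $\fh_+$ by
\begin{equation}\label{eq:G}
G_+=m_+^{-1}Fm_+F,\qquad G_-=\check m_-^{-1}F\check m_-F,\qquad G=G_-G_+ .
\end{equation}
Then $G-1$ is a classical pseudo-differential operator of order $-1$. If $-1$ is not an eigenvalue of $G$, the same is true of the principal logarithm $\log G$, and we define the \emph{eta invariant of the memory} as the finite part
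\[
\eta(G)=\frac1{i\pi}\operatorname*{f.p.}_{z=0}\Tr\big(\log G\;|\cD|^{-z}\big)\in\R .
\]

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}. Then $D_\APS$ is Fredholm if and only if $-1$ is not an eigenvalue of $G$. In that case
\[
\ind D_\APS=\int_M\widehat{\mathrm A}\wedge\ch(E)-\frac{\eta(A_+)-\eta(A_-)}2-(\Hel_+-\Hel_-)-\frac{\eta(G)}2 .
\]
Here $\int_M$ means $\lim_{T\to\infty}\int_{|t|<T}$, and this limit exists.
\end{theorem}

Without gauge memory we have $G=1$, so $D_\APS$ is always Fredholm. If moreover $a_\pm=0$, the formula takes the same form as in \cite{BS,SW}. In particular, the index is $\int_M\widehat{\mathrm A}\wedge\ch(E)$ if in addition $\Sigma=\R^3$, $h_\pm=dx^2$ and $\nabla^\pm$ are flat. Gravitational radiation contributes no boundary term.

\begin{example}
Any smooth connection on the Einstein cylinder, restricted to Minkowski space and put in temporal gauge, satisfies Hypothesis \ref{hyp} with flat $\nabla^\pm$, as one sees by integrating its electric field in $t$. This includes the large Yang--Mills fields of \cite{CPS}.
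\end{example}

\begin{example}
The Fredholm property can fail. Let $N=2$, $m_-=1$ and $m_+=e^{i\alpha Z}$, where $Z$ is $\omega\cdot\sigma$ acting on $\C^N$. Then
\[
m_+(1+G)=2\cos\alpha+i\sin\alpha\,(Z+FZF).
\]
The self-adjoint operator $Z+FZF$ annihilates $\Pi_+\varepsilon$, where $\varepsilon\in\C^2\otimes\C^2$ is the antisymmetric tensor. Hence $D_\APS$ is Fredholm exactly when $\cos\alpha\ne0$.
\end{example}

\subsection{Plan of the proofs}
In \cite{BS,SW} the Fredholm property holds because the incoming and outgoing spectral projections differ by a compact operator. Here this is false whenever $G\ne1$, and the failure occurs at zero energy. We proceed as follows.
\begin{enumerate}
\item In \S\ref{sec:dirac} we write $D=\partial_t+iH(t)$, in a gauge where the memory becomes a self-similar potential.
\item In \S\ref{sec:energy} we show that $H(t)$, in the Heisenberg picture, has limits $H^\pm$ as $t\to\pm\infty$. Radiation always couples to the spinor component whose flux through light cones is bounded, and this compensates for its slow decay.
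\item In \S\ref{sec:model} we solve the self-similar model, and prove that it describes $H^\pm$ near zero energy, in norm and with a power rate.
\item In \S\ref{sec:fredholm} we reduce $D_\APS$ to a Wiener--Hopf operator in the logarithm of the energy. Its index is the sum of two spectral flows, which we compute in \S\ref{sec:index}.
\end{enumerate}

\subsection{Bibliographical remarks}
For compact Cauchy surfaces there are also local \cite{BS3} and equivariant \cite{IR} versions of \cite{BS}, and a recent proof by Wick rotation due to Amar \cite{Amar}. Non-compact Cauchy surfaces were treated by Braverman \cite{Brav}, with a confining potential, and by Damaschke \cite{Dam}, for Galois coverings. On perturbations of Minkowski space, Fredholm and spectral theory was developed for the wave operator by Gell-Redman--Haber--Vasy \cite{GHV}, and for the squared Dirac operator by Dang--Vasy--Wrochna \cite{DVW}. The closest index formulae are those of Matsui \cite{Mat} and Bunke--Hirschmann \cite{BH} for scattering operators. There the metric is static and the index is purely topological, with no contribution from radiation.

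In physics, the idea that radiation corrects the integrated anomaly goes back to Christ \cite{Christ}; see also \cite{FKS,Khoze,KL}. The Chern--Simons flux through null infinity was related to helicity and memory by del R\'io \cite{dR} and del R\'io--Agullo \cite{dRA}. A gravitational flux term is also proposed there. We find that it vanishes under Hypothesis \ref{hyp}, in agreement with \cite{LZ}. We have not found the operator $G$, the Fredholm criterion or the invariant $\eta(G)$ in the literature.

Several of our tools are borrowed. Lemma \ref{lem:flux} is a version of Alinhac's ghost weight estimate \cite{Al}. Asymptotic energies are a standard device of scattering theory \cite{DG}. At high energy we use the first step of the Egorov type constructions of \cite{SW,GS}. The algebra in \S\ref{ss:wh} is used in the spirit of Kellendonk--Richard \cite{KR}. Lemma \ref{lem:rank} is a Birman--Schwinger principle, cf.\ \cite{Push}, and \S\ref{ss:eta} is a trace defect computation as in \cite{MN}.

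\section{The Dirac operator and its evolutionary form}\label{sec:dirac}

\subsection{Geometric setup}\label{ss:setup}
We may assume $\delta<\frac13$. The letter $\kappa$ denotes a positive constant, depending only on $\delta$, which may decrease from line to line. The constant $T_0$ is large.

We orient $M$ by $dt\wedge dx^1\wedge dx^2\wedge dx^3$, and $\Sph$ by its outward normal. In an oriented $h(t)$-orthonormal frame, $A(t)=-i\sum_j\sigma_j\nabla_{e_j}$. All operators act on half-densities over $\Sigma$. Then $D=\nabla_t+iA(t)$ is the Dirac operator of $M$ on spinors of one chirality, up to a bundle isomorphism \cite{BGM}.

Fix a metric $h_*$ equal to $dx^2$ on the end. The positive square root of $h(t)$ relative to $h_*$ identifies their spinor bundles, so all $A(t)$ act in one Hilbert space $\cH$. The time component $\theta$ of the spin connection then satisfies
\[
|\theta|\lesssim|h-h_*|\,|\partial_th|\lesssim\rho^{-1-\delta}.
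\]

Let $H_0=-i\sigma\cdot\nabla$ on $L^2(\R^3;\C^2\otimes\C^N)$. We identify this space with $\cH$ by any unitary map which is the identity on sections supported in the end. Let $\zeta$ be a smooth cutoff supported in $\{|x|>1\}$ and equal to $1$ for $|x|\ge2$. Let $\Hd$ be the completion of the compactly supported smooth spinors on $\Sigma$ for the norm $\|\nabla\psi\|+\|r^{-1}\psi\|$, where $\nabla$ is a fixed connection, trivial on the end. Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\|(1-\zeta)\psi\|+\|\zeta\psi\|_{\Hd}\lesssim\|H_0\psi\| .
\end{equation}
For self-adjoint operators $X,Y$ and $\lambda>0$ we write
\[
P(X)=\one_{(0,\infty)}(X),\qquad d_\lambda(X,Y)=\lambda\big\|(X-i\lambda)^{-1}-(Y-i\lambda)^{-1}\big\| .
\]

\subsection{Reduction to an evolution equation}
Since $U(N)$ is connected and $\pi_2(U(N))=0$, there are smooth homotopies $m_{\pm,s}$, $s\in[0,1]$, from $1$ to $m_\pm$. Put $\gamma_\pm(x)=m_{\pm,\vartheta(|x|)}(\omega)$. For $\pm t>0$ let $\gamma=\gamma_\pm(x/|t|)$, and define on $\R^3$ the Hermitian potentials
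\[
\Vm=-i\one_{|x|<|t|}\,\gamma^{-1}(\partial_t\gamma+\sigma\cdot\nabla\gamma),\qquad
\Vm_\ell=\vartheta\Big(\frac{|t|-|x|}\ell\Big)\Vm .
\]
The first is homogeneous of degree $-1$ and supported in $|t|/4\le|x|\le|t|$. The second is smooth, and $|\partial_{t,x}^j\Vm_\ell|\lesssim|t|^{-1}\ell^{-j}$ for $\ell\le|t|$.

Let $|t|\in[T,2T]$ with $T\ge T_0$. Put $\ell_T=T^{1-\delta/2}$, $\Omega_\ell=\{||t|-r|\le\ell\}$, and $\Pi=\Pi_\mp$ for $\pm t>0$. A \emph{null potential of width $\ell$} is a matrix function $Z=O(T^{-1})$, supported in $\Omega_\ell$, which anticommutes with $\sigma\cdot\omega$. It satisfies
\begin{equation}\label{eq:null}
Z=\Pi Z+Z\Pi .
\end{equation}
For example, $\Vm-\Vm_\ell$ is a null potential of width $\ell$ if $\ell\le T$.

\begin{lemma}\label{lem:red}
After a gauge transformation, $D=\partial_t+iH(t)$ with $H=B+V$. Here $V$ is a Hermitian potential and $B(t)$ is a twisted Dirac operator of $h(t)$. Moreover, $\|H(t)-A(t)\|\lesssim\jp t^{-1}$, and the following holds.
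\begin{enumerate}
\item[(a)] The coefficients of $H$ are bounded with all derivatives, and $|V|\lesssim\rho^{-1}$. The coefficients of $\dot H$ tend to zero as $r\to\infty$, locally uniformly in $t$.
\item[(b)] The family $B(t):\Hd\to\cH$ is norm continuous on $[-\infty,+\infty]$, and $B(\pm\infty)$ is gauge equivalent to $A_\pm$. Uniformly in $t$,
\begin{equation}\label{eq:BH0}
\|(B(t)\zeta-\zeta H_0)\psi\|\lesssim\big\||H_0|^{1+\delta/2}\psi\big\| .
\end{equation}
\item[(c)] For $|t|\in[T,2T]$, $V-\Vm$ is the sum of a null potential of width $\ell_T$ and a potential which is $O(T^{-1-\kappa})$.
\item[(d)] For $|t|\in[T,2T]$, with $[\psi]=\|\one_{\Omega_{\ell_T}}\Pi\psi\|+T^{-\kappa}\|\psi\|$,
\[
|\jp{\varphi,\dot B\psi}|\lesssim T^{-1}\big([\varphi]\,\|\psi\|_{\Hd}+\|\varphi\|_{\Hd}[\psi]\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 Let $\underline t\ge8$ be a smooth function of $t$, equal to $8$ near $0$ and to $|t|$ for large $|t|$. For $\pm t\ge0$ we multiply sections by $\gamma_\pm(x/\underline t)^{-1}\gamma_\pm(x/8)$. This is the identity near $t=0$, for $|x|\le2$ and for $|x|\ge\underline t/2$. Let $\hat\nabla^\pm$ be the transform of $\nabla^\pm$ by $\gamma_\pm(x/8)$; its connection form is in $S^{-1-\delta}$. The only change in Hypothesis \ref{hyp} is that now
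\begin{equation}\label{eq:gauge}
\nabla^E=\hat\nabla^\pm+\gamma^{-1}d\gamma+a'\quad\text{in } r\le|t|/2 .
\end{equation}
Let $B(t)$ be twisted by a smooth convex combination of $\hat\nabla^+$ and $\hat\nabla^-$ which equals $\hat\nabla^\pm$ for $\pm t\ge1$. Then (a) and the bound on $H-A$ are immediate.

\step2 On the end, $B(t)-H_0$ has first order coefficients $O(r^{-\delta})$, and zeroth order coefficient
\[
O\big(r^{-1-\delta}+\one_{r\ge|t|/2}\,r^{-1}\jp u^{-\delta}\big).
\]
These are bounded in $L^{6/\delta}$ and $L^{6/(2+\delta)}$ respectively, uniformly in $t$. So \eqref{eq:BH0} follows from the H\"older and Sobolev inequalities. Similarly, $B(t)-B(\pm\infty)$ has first order coefficients $O(|t|^{-\delta})$. Its zeroth order coefficient is $O(|t|^{-\delta}r^{-1})$ plus a term with $L^3$ norm $O(|t|^{-\delta})$. This proves (b).

\step3 Up to $O(\rho^{-1-\delta})$, the difference $V-\Vm$ vanishes for $r\le|t|/2$, and equals
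\[
-i\sigma\cdot\big(a_\pm(u)-\one_{r<|t|}m_\pm^{-1}dm_\pm\big)
\]
for $r\ge|t|/2$. This anticommutes with $\sigma\cdot\omega$. Outside $\Omega_{\ell_T}$ we have $|u|\gtrsim\ell_T$, and $u$ has the sign of $|t|-r$. This proves (c).

\step4 On half-densities, the Bourguignon--Gauduchon variation formula \cite{BG,BGM} reads
\[
\jp{\varphi,[\partial_t+\theta,B]\psi}=\frac i4\sum_{j,k}\Big(\jp{\varphi,\dot h_{jk}\sigma_j\nabla_k\psi}-\jp{\dot h_{jk}\sigma_j\nabla_k\varphi,\psi}\Big)
\]
in an orthonormal frame. The term $[\theta,B]$ is bounded by $T^{-1-\kappa}(\|\varphi\|\|\psi\|_{\Hd}+\|\varphi\|_{\Hd}\|\psi\|)$. With errors of the same size, we may replace $\dot h$ by $\one_{\Omega_{\ell_T}}r\partial_uC_\pm$, and the frame and connection by the Cartesian ones. For the connection we use
\begin{equation}\label{eq:shell}
T^{-2}\|\one_{\Omega_{\ell_T}}\psi\|\lesssim T^{-2}(T^2\ell_T)^{1/3}\|\psi\|_{L^6}\lesssim T^{-1-\kappa}\|\psi\|_{\Hd}.
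\end{equation}
We are left with $\jp{\varphi,Z^k\partial_k\psi}$ and the symmetric term. Here the $Z^k$ are null potentials, $\omega_kZ^k=0$, and the derivatives of $Z^k$ tangent to the spheres are $O(T^{-2})$. Apply \eqref{eq:null}. The term $\jp{\Pi\varphi,Z^k\partial_k\psi}$ has the required bound. In $\jp{\varphi,Z^k\Pi\partial_k\psi}$ we integrate by parts on the spheres and use \eqref{eq:shell} again. This proves (d).
\end{proof}

Let $U(t,t')$ be the unitary propagator of $\partial_t+iH(t)$. We write $U(t)=U(t,0)$ and $\widetilde X(t)=U(t)^*X(t)U(t)$. Since $H(t):\Hd\to\cH$ is uniformly bounded, \eqref{eq:hardy} gives
\begin{equation}\label{eq:short}
\|(U(t)-1)\psi\|\lesssim\jp t\|H_0\psi\| .
\end{equation}

\subsection{Dirac operators on the Cauchy surfaces}
Let $\mathcal F$ be the space of self-adjoint finite rank operators with range in $C_c^\infty$. For $K\in\mathcal F$, we call $B(t)+K$ \emph{regular} if it is an isomorphism $\Hd\to\cH$.

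\begin{lemma}\label{lem:reg}
For each $t$ there is $K\in\mathcal F$ such that $B(t)+K$ is regular. For $|t|\ge T_0$, $B(t)$ is regular with uniformly bounded inverse. If $X=B(t)+K$ is regular and $\lambda\le1$, then
\begin{equation}\label{eq:lowstat}
d_\lambda(X,H_0)\lesssim\lambda^\kappa,\qquad d_\lambda\big(U(t)^*XU(t),H_0\big)\lesssim\lambda^\kappa+\lambda\jp t,
\end{equation}
with constants depending only on $K$ and on the norm of the inverse.
\end{lemma}

\begin{proof}
\step1 For large $r$, $B(t)$ is a small perturbation of $H_0$. Together with interior ellipticity, this gives $\|\psi\|_{\Hd}\lesssim\|B(t)\psi\|+\|\one_{r<L}\psi\|$ for some $L$. So $B(t):\Hd\to\cH$ has finite dimensional kernel and closed range. The orthogonal complement of the range is the $L^2$ kernel.

The two kernels coincide. Indeed, if $B(t)\psi=0$, then $|H_0\zeta\psi|\lesssim r^{-\delta}(|\nabla\psi|+r^{-1}|\psi|)$. For $0\le\mu\le1$, the Stein--Weiss and weighted Calder\'on--Zygmund inequalities on $\R^3$ give
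\[
\||x|^{\mu}\nabla H_0^{-1}f\|+\||x|^{\mu-1}H_0^{-1}f\|\lesssim\||x|^\mu f\| .
\]
Starting from $\psi\in\Hd$ and raising $\mu$ in steps of at most $\delta$, we get $\psi\in L^2$.

Hence $B(t)$ has index zero, also for $t=\pm\infty$. The second claim now follows from Hypothesis \ref{hyp}(2) and Lemma \ref{lem:red}(b). For the first, take a small multiple of any $K\in\mathcal F$ which is positive definite on $\Ker B(t)$.

\step2 Let $R=(X-i\lambda)^{-1}$, $R_0=(H_0-i\lambda)^{-1}$ and $Q=\one_{|H_0|\le\lambda^{1/2}}$. By regularity, $R$ and $R^*$ are uniformly bounded from $\cH$ to $\Hd$. Hence $(1-\zeta)R^*=O(1)$ and $H_0\zeta R^*=O(1)$, and so $R(1-Q)=O(\lambda^{-1/2})$. The same bounds hold for $R_0$. It follows that
\[
\begin{aligned}
\lambda(R-R_0)&=\lambda(R\zeta-\zeta R_0)Q+O(\lambda^{1/2})\\
&=-\lambda R(X\zeta-\zeta H_0)R_0Q+O(\lambda^{1/2}).
\end{aligned}
\]
This is $O(\lambda^{\delta/4})$, because \eqref{eq:BH0} also holds for $X$. The second bound follows from the first and \eqref{eq:short}.
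\end{proof}

\section{Asymptotic energies}\label{sec:energy}

We treat $t\to+\infty$; the other limit is analogous. When differentiating scalar products of $L^2$ solutions we argue by density, treating bounded potentials as source terms.

\subsection{Flux through light cones}
For $\psi\in C([T,2T];\cH)$ put
\[
\|\psi\|_T=\sup_t\|\psi(t)\|+\int_T^{2T}\|(\partial_t+iH)\psi\|\,dt .
\]

\begin{lemma}\label{lem:flux}
Let $\ell_T\le\ell\le T/4$, and let $Z$ be a null potential of width $\ell$. Then
\begin{gather*}
\frac1T\int_T^{2T}\|\one_{\Omega_\ell}\Pi\psi\|\,dt\lesssim(\ell/T)^{1/2}\|\psi\|_T,\\
\int_T^{2T}|\jp{\varphi,Z\psi}|\,dt\lesssim(\ell/T)^{1/2}\|\varphi\|_T\|\psi\|_T .
\end{gather*}
In each of the norms $\|\cdot\|_T$, one may replace $H$ by $H_0$ plus any bounded Hermitian potential.
\end{lemma}

\begin{proof}
Let $w=w_0((t-r)/\ell)$, where $w_0'\ge0$ is smooth, supported in $[-2,2]$, and equal to $1$ on $[-1,1]$. Then
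\[
\partial_tw+i[H,w]=\ell^{-1}w_0'\,\big(2\Pi+O(T^{-\delta})\big).
\]
Integrating $\frac d{dt}\jp{\psi,w\psi}$ gives $\int\|\one_{\Omega_\ell}\Pi\psi\|^2dt\lesssim(\ell+T^{1-\delta})\|\psi\|_T^2$. Now use the Cauchy--Schwarz inequality and \eqref{eq:null}.
\end{proof}

\subsection{Large-time evolution of resolvents}

\begin{proposition}\label{prop:key}
For $t\ge T\ge T_0$ and all $\lambda>0$,
\[
d_\lambda\big(\widetilde B(t),\widetilde B(T)\big)\lesssim T^{-\kappa}+(\lambda T)^{-1/4}.
\]
The last term can be omitted if $\Vm=0$. The estimate also holds for the evolution with $B=H_0$ and $V=\Vm$.
\end{proposition}

\begin{proof}
By dyadic summation we may assume $t\le2T$. Since $d_\lambda\le2$, we may also assume $\lambda T\ge16$. Put
\[
\ell=\max\big(\ell_T,(T/\lambda)^{1/2}\big),\qquad R=(B+\Vm_\ell-i\lambda)^{-1},\qquad Z=V-\Vm_\ell .
\]
As $d_\lambda(B,B+\Vm_\ell)\lesssim(\lambda T)^{-1}$, it suffices to bound the variation of $\lambda\widetilde R$.

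By Lemma \ref{lem:reg}, $R$ and $R^*$ are uniformly bounded from $\cH$ to $\Hd$. Lemma \ref{lem:red}(d) and $\lambda\ell\ge1$ then give
\[
\lambda\|\dot R\|+\lambda\|[Z,R]\|\lesssim T^{-1}.
\]
Let $\varphi,\psi$ be solutions of norm one, and put $\varphi_1=\lambda R^*\varphi$ and $\psi_1=\lambda R\psi$. Since $[H,R]=[Z,R]$, the last bound shows that $\|\varphi_1\|_T+\|\psi_1\|_T\lesssim1$. Also $\|\varphi_1\|_{\Hd}+\|\psi_1\|_{\Hd}\lesssim\lambda$. Now
\[
\frac d{dt}\jp{\varphi,\lambda R\psi}
=-\lambda^{-1}\jp{\varphi_1,\dot B\psi_1}-\lambda^{-1}\jp{\varphi_1,(\partial_t\Vm_\ell)\psi_1}
+i\jp{\varphi,Z\psi_1}-i\jp{\varphi_1,Z\psi}.
\]
We integrate the absolute value of each term over $[T,2T]$. The first gives $O(T^{-\kappa})$, by Lemmas \ref{lem:red}(d) and \ref{lem:flux}. The second gives $O((\lambda\ell)^{-1})$. The last two give $O((\ell/T)^{1/2}+T^{-\kappa})$, by Lemmas \ref{lem:red}(c) and \ref{lem:flux}. This proves the estimate.

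If $\Vm=0$, take $\ell=\ell_T$; then no condition on $\lambda$ is used. For $B=H_0$ and $V=\Vm$ the proof is the same.
\end{proof}

\subsection{High energies}
Let $\overline\R=[-\infty,+\infty]$. The algebra $C(\overline\R)$ is generated by $1$ and $f_0(x)=x/\jp x$.

\begin{proposition}\label{prop:energy}
There are self-adjoint operators $H^\pm$ such that, for all $f\in C(\overline\R)$,
\[
f(\widetilde H(t)),\ f(\widetilde B(t)),\ f(\widetilde A(t))\longrightarrow f(H^\pm)\quad\text{in norm as }t\to\pm\infty .
\]
The operator $f(\widetilde H(t))-f(H(0))$ is compact and norm continuous in $t$. In particular, $f(H^\pm)-f(H(0))$ is compact.
\end{proposition}

\begin{proof}
\step1 We use Seeley's theorem in bounded geometry \cite{ALNV,GS}. Since $1+H(t)^2$ is uniformly elliptic with scalar principal symbol, and its coefficients are bounded with all derivatives, the theorem shows that $\jp{H(t)}^{\pm1}$ are uniform pseudo-differential operators of order $\pm1$ with scalar principal symbols. They are bounded in this class together with their $t$-derivatives.

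Let $\Phi=f_0(H)$ and $Z=\frac i2\Phi\dot\Phi\jp H^{-1}$. Modulo operators of order $-1$ we have $\Phi^2\equiv1$ and $\Phi\dot\Phi\equiv-\dot\Phi\Phi$, and therefore $i[H,Z]\equiv-\dot\Phi$. Thus both $Z$ and $\partial_t(\Phi+Z)+i[H,\Phi+Z]$ are uniformly bounded from $L^2$ to $H^1$.

On $[T,2T]$ we have $\|\dot H\psi\|\lesssim T^{-1}\|H\psi\|+\|\psi\|$. By Gronwall's lemma, $U(t,t')$ is $O(T)$ on $H^1$ for $t,t'\in[T,2T]$. Integrating the Heisenberg derivative of $\Phi+Z$ and taking adjoints, we get
\begin{equation}\label{eq:egorov}
\big\|\big(\widetilde\Phi(t)-\widetilde\Phi(t')\big)\jp{\widetilde H(t')}\big\|\lesssim T^2,\qquad t,t'\in[T,2T].
\end{equation}
In the same way, the left side is finite for all $t,t'\in\R$.

\step2 Fix an even function $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. Put $\chi_t=\chi(\widetilde H(t)/\Lambda)$ and $\Phi_t=\widetilde\Phi(t)$. Then
\begin{equation}\label{eq:split}
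\Phi_t-\Phi_{t'}=(\Phi_t-\Phi_{t'})(1-\chi_{t'})+(\Phi_t\chi_t-\Phi_{t'}\chi_{t'})-\Phi_t(\chi_t-\chi_{t'}).
\end{equation}
The derivative of $(\widetilde H-i)^{-1}$ is $-U^*(H-i)^{-1}\dot H(H-i)^{-1}U$, which is compact by Lemma \ref{lem:red}(a). So the last two terms of \eqref{eq:split} are compact, by Lemma \ref{lem:fc}. The first tends to zero as $\Lambda\to\infty$. Hence $\Phi_t-\Phi_{t'}$ is compact. It is norm continuous because $\partial_t\Phi_t=U^*\dot\Phi U$ is bounded.

\step3 Proposition \ref{prop:key} gives $d_\lambda(\widetilde H(t),\widetilde H(T))\lesssim T^{-\kappa}$, uniformly in $\lambda\ge1$ and $t\ge T$. So the resolvents converge in norm. By the uniformity, $-i\lambda$ times their limit tends strongly to $1$ as $\lambda\to\infty$. The limit is therefore the resolvent of a self-adjoint operator $H^+$.

Now take $t,t'\in[T,2T]$ and $\Lambda=T^3$ in \eqref{eq:split}. The first term is $O(T^{-1})$ by \eqref{eq:egorov}. The function $f_0\,\chi(\cdot/\Lambda)$ is a sum of $O(\log T)$ functions $f_j(\cdot/2^j)$, $j\ge0$, with $f_j$ bounded in $C_c^\infty$. By Lemma \ref{lem:fc}, the other two terms are $O(T^{-\kappa}\log T)$. Hence $\Phi_t$ converges in norm, necessarily to $f_0(H^+)$. The same lemma lets us replace $H$ by $B$ or $A$.
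\end{proof}

\section{The self-similar model}\label{sec:model}

\subsection{Free waves and their trace on the light cone}
In \S\S4.1--4.2 we work on $\R^3$, with $r=|x|$. We recall the translation representation \cite{LP}. For $f\in C_c^\infty(\R\times\Sph)$ with $\Pi_+f=f$, the function
\begin{equation}\label{eq:plane}
\psi(t,x)=-\frac1{2\pi}\int_{\Sph}\partial_uf(t-x\cdot\omega',\omega')\,d\omega'
\end{equation}
solves $(\partial_t+iH_0)\psi=0$. The map $f\mapsto\psi(0)$ extends to a unitary map $L^2(\R_u;\fh_+)\to\cH$, under which $H_0=i\partial_u$, and
\begin{equation}\label{eq:rad}
\|\psi(t)-r^{-1}f(t-r,\omega)\|\to0\quad\text{as }t\to+\infty .
\end{equation}
Let $\Gamma\psi(v,\omega)$ be the value of $r\Pi_-\psi$ at $t=r=v/2$. A direct computation and conservation of charge give, for $t>0$,
\begin{equation}\label{eq:cone}
(\partial_t+iH_0)(\one_{r<t}\psi)=2\delta_0(t-r)\Pi_-\psi,\qquad
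\|\one_{r<t}\psi(t)\|=\|\one_{v<2t}\Gamma\psi\|_{L^2(\R_+;\fh_-)} .
\end{equation}

\begin{lemma}\label{lem:trace}
The trace $\Gamma\psi$ depends only on $f|_{u>0}$. It is given by the unitary Mellin multiplier $u^{-1/2+i\tau}Y\mapsto v^{-1/2+i\tau}\Gamma(\tau)Y$, where
\[
\Gamma(\tau)=F\,k(\tau,|\cD|),\qquad k(\tau,n)=\prod_{j=1}^n\frac{j-\frac12-i\tau}{j-\frac12+i\tau}.
\]
\end{lemma}

\begin{proof}
Let $f=f(u)Y$ with $Y\in\fh_+$ and $|\cD|Y=nY$. Then $Y+FY$ and $Y-FY$ are spherical harmonics of degrees $n-1$ and $n$. Let $L_n$ be the Legendre polynomials. The Funk--Hecke formula and \eqref{eq:plane} give
\[
\Gamma\psi(2r)=-\frac r2\int_{-1}^1f'\big(r(1-\mu)\big)(L_{n-1}-L_n)(\mu)\,d\mu\;FY .
\]
This is a multiplicative convolution, and we find its multiplier by inserting $f=u^z$ with $z=-\frac12+i\tau$. The integral converges, since $L_{n-1}(1)=L_n(1)$. For $\operatorname{Re}z>0$ one has
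\[
\int_{-1}^1(1-\mu)^{z-1}L_n(\mu)\,d\mu=2^z\frac{(1-z)_n}{(z)_{n+1}},
\]
where $(z)_n=z(z+1)\cdots(z+n-1)$. By analytic continuation, the result is $(2r)^z\frac{(-z)_n}{(1+z)_n}FY$, as claimed.
\end{proof}

We now diagonalize $H_0$ and write the energy as $\pm e^{-y}$. This identifies $\cH$ with $L^2(\R_y;\C^2\otimes\fh_+)$, and
\[
H_0=\operatorname{diag}(e^{-y},-e^{-y}),\qquad P(H_0)=p:=\operatorname{diag}(1,0).
\]
Mellin multipliers become functions of $D_y=-i\partial_y$. Indeed, $e^{i\tau y}$ in the two components corresponds, up to a common factor, to $f=(\pm iu)^{-1/2+i\tau}$. Expressing $\one_{u>0}$ in this basis, we find that it equals $q(D_y)$, where
\[
q(\tau)=\frac1{2\cosh\pi\tau}\begin{pmatrix}e^{-\pi\tau}&i\\-i&e^{\pi\tau}\end{pmatrix}.
\]

\subsection{Solution of the model}
Let $G_+(\tau)=m_+^{-1}\Gamma(\tau)^{-1}m_+\Gamma(\tau)$, and define $G_-(\tau)$ in the same way from $\check m_-$. At $\tau=0$ these are the operators in \eqref{eq:G}. We define unitary operators $S_\pm=S_\pm(D_y)$ by
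\[
S_+(\tau)=1+q(\tau)\otimes(G_+(\tau)-1),\qquad S_-(\tau)=1+(1-q(\tau))\otimes(G_-(\tau)-1).
\]

\begin{lemma}\label{lem:S}
The operators $G_\pm(\tau)-1$ are compact and norm continuous in $\tau$. The operators $|H_0|^{1/4}S_\pm^*|H_0|^{-1/4}$ are bounded.
\end{lemma}

\begin{proof}
Let $m$ be $m_+$ or $\check m_-$. All iterated commutators of $FmF$ with $|\cD|$ are bounded. So its blocks between the eigenspaces of $|\cD|$ are $O(\jp{n-n'}^{-\infty})$. In $\Gamma(\tau)^{-1}m\Gamma(\tau)$ these blocks are multiplied by $k(\tau,n')/k(\tau,n)$.

In the strip $|\operatorname{Im}\tau|<\frac13$ this ratio is holomorphic and $O(\jp{n-n'})$. By Schur's test, $G_\pm(\tau)$ and their inverses are bounded and holomorphic in the strip. So is $q$, and hence so is $S_\pm(\tau)^{-1}$. Shifting the contour gives the second claim.

For fixed $\tau$ and $n-n'$, the ratio tends to $1$ as $n\to\infty$. Hence $\Gamma(\tau)^{-1}m\Gamma(\tau)-FmF$ is compact. Since $FmF-m$ is compact, the first claim follows.
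\end{proof}

\begin{lemma}\label{lem:model}
The equation $(\partial_t+iH_0+i\Vm)\psi=0$ has a strongly continuous unitary evolution $\Um(t)$ with $\Um(0)=1$, which satisfies \eqref{eq:short}. For $T\ge T_0$,
\begin{equation}\label{eq:modelrate}
d_\lambda\big(\Um(\pm T)^*H_0\Um(\pm T),\,S_\pm^*H_0S_\pm\big)\lesssim T^{-\kappa}+(\lambda T)^{-1/4}.
\end{equation}
The resolvents of $S_\pm^*H_0S_\pm$ and $H_0$ differ by a compact operator.
\end{lemma}

\begin{proof}
Let $t>0$. Lemma \ref{lem:trace} and \eqref{eq:cone} show that $\Gamma\Gamma^*=1$ and $e^{itH_0}\one_{r<t}e^{-itH_0}=\Gamma^*\one_{v<2t}\Gamma$. Define
\[
\begin{aligned}
\Um(t)&=\one_{r>t}e^{-itH_0}+\one_{r<t}\gamma^{-1}e^{-itH_0}\Gamma^*m_+\Gamma\\
&=(\one_{r>t}+\one_{r<t}\gamma^{-1})\,e^{-itH_0}\big(1+\Gamma^*\one_{v<2t}(m_+-1)\Gamma\big).
\end{aligned}
\]
The second line shows that $\Um(t)$ is unitary and tends strongly to $1$ as $t\to0$. The first line solves the equation off the cone. On the cone $\gamma=m_+$, so the two delta terms from \eqref{eq:cone} cancel. The bound \eqref{eq:short} holds because $|\Vm|\lesssim r^{-1}$.

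By \eqref{eq:rad}, $e^{itH_0}\Um(t)$ converges strongly to $\one_{u<0}+m_+^{-1}\Gamma^*m_+\Gamma=S_+$. So \eqref{eq:modelrate} follows from Proposition \ref{prop:key}. Let $R_0=(H_0-i)^{-1}$. The derivative $i\Um^*[\Vm,R_0]\Um$ of $\Um^*R_0\Um$ is compact, and it is uniformly bounded by Hardy's inequality. Hence $\Um^*R_0\Um-R_0$ is compact, and so is its norm limit.

The reflection $(t,x)\mapsto(-t,-x)$ turns the problem for $t<0$ into the one for $t>0$ with memory $\check m_-$. By \eqref{eq:plane} it acts as $f(u)\mapsto-f(-u)$. This gives the formula for $S_-$.
\end{proof}

\subsection{The low energy limit}

\begin{proposition}\label{prop:low}
For $0<\lambda\le1$ we have $d_\lambda(H^\pm,S_\pm^*H_0S_\pm)\lesssim\lambda^\kappa$. In particular, $\Ker H^\pm=\{0\}$.
\end{proposition}

\begin{proof}
We treat $H^+$, and may assume that $\lambda$ is small. We write $\approx$ for equality up to $O(\lambda^\kappa)$ in norm. With $\beta=\delta/20$, put
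\[
\ell=\lambda^{-1+3\beta},\qquad T_1=\lambda^{-1+2\beta},\qquad T=\lambda^{-1-\beta},\qquad Q=\one_{|H_0|\le\lambda^{1-\beta}} .
\]

\step1 We claim that $U(T)Q\approx\Um(T)Q$. Let $\psi=Q\psi$ have norm one. By \eqref{eq:short}, $U(T_1)\psi\approx\psi\approx\Um(T_1)\psi$. Let $\varphi$ solve
\[
(\partial_t+iH_0+i\Vm_\ell)\varphi=0,\qquad\varphi(T_1)=\psi .
\]
Commuting with $\nabla$ and $\nabla^2$ gives
\[
\tfrac d{dt}\|\nabla\varphi\|\lesssim(t\ell)^{-1},\qquad
\tfrac d{dt}\|\nabla^2\varphi\|\lesssim(t\ell)^{-1}\big(\|\nabla\varphi\|+\ell^{-1}\big).
\]
Hence $\|\nabla^j\varphi\|\lesssim\lambda^{j(1-4\beta)}$ on $[T_1,T]$ for $j=1,2$. In particular $\zeta\varphi\approx\varphi$. If $\psi'$ is a solution of $(\partial_t+iH)\psi'=0$ of norm one, then
\[
\frac d{dt}\jp{\psi',\zeta\varphi}=i\jp{\psi',(B\zeta-\zeta H_0)\varphi}+i\jp{\psi',(V-\Vm_\ell)\zeta\varphi}.
\]
By \eqref{eq:BH0}, the integral of the first term over $[T_1,T]$ is $O(T\lambda^{(1-4\beta)(1+\delta/2)})=O(\lambda^\kappa)$. On a dyadic interval $[T',2T']$, the difference $V-\Vm_\ell$ is a null potential of width $\max(\ell,\ell_{T'})$ plus $O(T'^{-1-\kappa})$. By Lemma \ref{lem:flux}, the integral of the second term is $O((\ell/T_1)^{1/2}+T_1^{-\kappa})$. Thus $U(T)\psi\approx\varphi(T)$. The same argument, without $\zeta$ and without the first term, gives $\Um(T)\psi\approx\varphi(T)$.

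\step2 Let $Y=\lambda S_+^*(H_0-i\lambda)^{-1}S_+$. By Lemma \ref{lem:S}, the operators $|H_0|^{1/4}Y$ and $|H_0|^{1/4}Y^*$ are $O(\lambda^{1/4})$. So $Y\approx QYQ$. Step 1, \eqref{eq:modelrate} and \eqref{eq:lowstat} now give, in turn,
\[
U(T)YU(T)^*\approx\Um(T)Y\Um(T)^*\approx\lambda(H_0-i\lambda)^{-1}\approx\lambda(B(T)-i\lambda)^{-1}.
\]
By Proposition \ref{prop:key}, it follows that $Y\approx\lambda(H^+-i\lambda)^{-1}$.

Finally, $Y\to0$ strongly as $\lambda\to0$, while $-i\lambda(H^+-i\lambda)^{-1}$ is the identity on $\Ker H^+$.
\end{proof}

\section{The Fredholm property}\label{sec:fredholm}

\subsection{Reduction to a pair of projections}
Let $P^\pm=P(H^\pm)$.

\begin{lemma}\label{lem:pair}
The operator $D_\APS$ is Fredholm if and only if $P^+:\Ran P^-\to\Ran P^+$ is Fredholm, and then their indices agree.
\end{lemma}

\begin{proof}
Since $\mathcal Y\subset L^1(\R;\cH)$, each $\psi\in\mathcal X$ has limits $\psi^\pm=\lim_{t\to\pm\infty}U(t)^*\psi(t)$. The map $\psi\mapsto(\psi^-,D\psi)$ is an isomorphism onto $\cH\oplus\mathcal Y$. Moreover $\psi^+=\psi^-+ID\psi$, where $If=\int U(t)^*f(t)\,dt$ maps $\mathcal Y$ onto $\cH$.

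By Proposition \ref{prop:energy} and $\Ker H^\pm=\{0\}$, the spectral projections of $\widetilde A(t)$ for the half-lines converge strongly to those of $H^\pm$. So \eqref{eq:aps} means $P^+\psi^+=0$ and $\psi^-\in\Ran P^-$. The two kernels are therefore isomorphic. The range of $D_\APS$ is the preimage of $P^+\Ran P^-$ under the surjection $P^+I:\mathcal Y\to\Ran P^+$, so the cokernels are isomorphic too.
\end{proof}

We now switch off the memory. For $s\in[0,1]$, let $V^{\mathrm m,s}$ and $S_{\pm,s}$ be defined as before, from the maps $m_{\pm,s}$ and the homotopies $s'\mapsto m_{\pm,ss'}$. Using the smoothing with $\ell=1$, replace $V$ by
\[
V+\vartheta(|t|/T_0)\big(V^{\mathrm m,s}_1-\Vm_1\big),
\]
and keep $B$ unchanged. Properties (a)--(d) of Lemma \ref{lem:red} still hold, with $V^{\mathrm m,s}$ in place of $\Vm$. So all the estimates above hold uniformly in $s$. We get asymptotic energies $H_s^\pm$ and projections $P_s^\pm$, with $P_1^\pm=P^\pm$ and $S_{\pm,0}=1$. At finite times the propagator is norm continuous in $s$. Hence, for $f\in C(\overline\R)$, the compact operator $f(H_s^\pm)-f(H(0))$ is norm continuous in $s$.

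Let $\chi_+=\chi\one_{(0,\infty)}$, $f_\infty=\one_{(0,\infty)}-\chi_+$ and $\chi_1(x)=\chi_+(x)-\chi_+(2x)$. Suppose that $d_\lambda(X,Y)\lesssim\lambda^\kappa$ for $\lambda\le1$. Then Lemma \ref{lem:fc} gives the norm convergent expansion
\begin{equation}\label{eq:dyadic}
P(X)=f_\infty(X)+\chi_+(Y)+\sum_{\lambda=2^{-j},\ j\ge0}\big(\chi_1(X/\lambda)-\chi_1(Y/\lambda)\big).
\end{equation}

\subsection{The evolution without memory}
For orthogonal projections $P,Q$ with compact difference, let
\[
\ind(P,Q)=\dim(\Ran P\cap\Ker Q)-\dim(\Ker P\cap\Ran Q).
\]
This is minus the index of $P:\Ran Q\to\Ran P$. It is additive, it vanishes if $\|P-Q\|<1$, and it equals $\Tr(P-Q)$ if $P-Q$ is trace class \cite{ASS}.

By Lemma \ref{lem:reg}, we can choose $-T_0=t_0<\dots<t_n=T_0$ and $K_1,\dots,K_n\in\mathcal F$ such that $B(t)+K_j$ is regular on $[t_{j-1},t_j]$. Put $K_0=K_{n+1}=0$.

\begin{proposition}\label{prop:nomem}
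The operator $P_0^+-P_0^-$ is compact, and
\begin{equation}\label{eq:jumps}
\ind(P_0^+,P_0^-)=\sum_{j=0}^n\ind\big(P(B(t_j)+K_{j+1}),\,P(B(t_j)+K_j)\big).
\end{equation}
\end{proposition}

\begin{proof}
We use the evolution with $s=0$. By Propositions \ref{prop:key} and \ref{prop:low} and by \eqref{eq:lowstat},
\[
d_\lambda\big(\widetilde B(\pm T),H_0^\pm\big)\lesssim\min(T^{-\kappa},\lambda^\kappa+\lambda T).
\]
The sum of this over dyadic $\lambda\le1$ tends to zero as $T\to\infty$. With \eqref{eq:dyadic} and Proposition \ref{prop:energy}, this shows that $P(\widetilde B(\pm T))\to P_0^\pm$ in norm.

Next, let $X(t)=B(t)+K$ be regular on a compact interval. Apply \eqref{eq:dyadic} to $\widetilde X(t)$ and $H_0$. The series converges uniformly in $t$, by \eqref{eq:lowstat}. The operator $X-H$ is bounded, norm continuous and relatively compact. So, by Lemma \ref{lem:fc} and Proposition \ref{prop:energy}, each term is norm continuous in $t$ and constant modulo compact operators. The same is then true of $P(\widetilde X(t))$, and such an interval contributes nothing to the index.

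It remains to consider the jumps at the $t_j$. If $X$ is regular and $f\in C_c^\infty$, then $|\jp{f,\psi}|\lesssim\|X\psi\|$, so $f$ is in the range of the self-adjoint operator $X$. Hence Lemma \ref{lem:rank} applies, and the jumps are trace class. Additivity gives \eqref{eq:jumps}.
\end{proof}

\subsection{A Wiener--Hopf operator}\label{ss:wh}
As a function of $y$, $\chi(H_0)$ equals $0$ near $-\infty$ and $1$ near $+\infty$. Let $\fT$ be the set of operators
\[
c(D_y)\chi(H_0)+\text{compact},
\]
where $c$ is a norm continuous function on $\R$, vanishing at infinity, with values in the compact operators on $\C^2\otimes\fh_+$. This is the Wiener--Hopf $C^*$-algebra tensored with the compact operators. The symbol map $X\mapsto c$ is a $*$-homomorphism, whose kernel consists of the compact operators. By the Gohberg--Krein theorem \cite{GK}, $1+X$ is Fredholm if and only if $1+c(\tau)$ is invertible for all $\tau$. Its index is then the winding number of $1+c$. In our convention, the symbol $(\tau-i)/(\tau+i)$ has winding number and index $1$.

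Let $G_s$ be defined by \eqref{eq:G} from $m_{\pm,s}$. We write $\sfl_{-1}(G_s)$ for the net number of eigenvalues which cross $-1$ anticlockwise as $s$ goes from $0$ to $1$.

\begin{theorem}\label{thm:fred}
The operator $D_\APS$ is Fredholm if and only if $-1$ is not an eigenvalue of $G$. In that case
\[
\ind D_\APS=-\ind(P_0^+,P_0^-)+\sfl_{-1}(G_s).
\]
\end{theorem}

\begin{proof}
\step1 Write $S=S_{\pm,s}$, and apply \eqref{eq:dyadic} to $H_s^\pm$ and $S^*H_0S$. By Proposition \ref{prop:low}, the series converges uniformly in $s$, so $P_s^\pm$ is norm continuous in $s$. By Lemmas \ref{lem:model} and \ref{lem:fc}, $S$ commutes with $f(H_0)$ modulo compact operators if $f\in C_c^\infty(\R)$. Therefore, modulo compact operators,
\[
P_s^\pm-P_0^\pm\equiv S^*\chi_+(H_0)S-\chi_+(H_0)\equiv(S^*pS-p)\chi(H_0).
\]
Since $[p,q(\tau)]\to0$ as $|\tau|\to\infty$, Lemma \ref{lem:S} shows that $P_s^\pm-P_0^\pm\in\fT$, with symbol $S(\tau)^*pS(\tau)-p$.

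\step2 We have $d_\lambda(H_0^\pm,H_0)\lesssim\lambda^\kappa$. So both $\chi(H_0^\pm/\Lambda)-\chi(H_0/\Lambda)$ and, by dyadic summation, $\chi_+(H_0^\pm/\Lambda)-\chi_+(H_0/\Lambda)$ are $O(\Lambda^\kappa)$. Hence $(P_0^\pm-p)\chi(H_0/\Lambda)\to0$ in norm as $\Lambda\to0$. If $X\in\fT$, then $(1-\chi(H_0/\Lambda))X$ is compact, and therefore so is $(P_0^\pm-p)X$. Thus multiplication by $P_0^\pm$, on either side, preserves $\fT$ and multiplies symbols by $p$.

\step3 Two nearby projections $P,P'$ are intertwined by the unitary part of $1+(P'-P)(2P-1)$. Subdividing $[0,1]$ and using Steps 1 and 2, we get norm continuous unitaries $W_s^\pm\in1+\fT$ with
\[
W_0^\pm=1,\qquad P_s^\pm=(W_s^\pm)^*P_0^\pm W_s^\pm .
\]
Let $W_s=W_s^+(W_s^-)^*$. The operator in Lemma \ref{lem:pair} is equivalent to $P_0^+W_1:\Ran P_0^-\to\Ran P_0^+$. By Proposition \ref{prop:nomem}, this equals $(P_0^+P_0^-)(P_0^-W_1P_0^-)$ modulo compact operators. The first factor is Fredholm of index $-\ind(P_0^+,P_0^-)$. The second factor, extended by the identity on $\Ker P_0^-$, lies in $1+\fT$.

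Let $w_s^\pm(\tau)$ be the symbol of $W_s^\pm$. By Step 1, the unitaries $w_s^\pm S_{\pm,s}^*$ commute with $p$. So the symbol $b_s=p\,w_s^+(w_s^-)^*p$ of $P_0^-W_sP_0^-$ agrees with $pS_{+,s}S_{-,s}^*p$ up to unitary factors on $\Ran p$. These factors are continuous in $(s,\tau)$, and differ from $1$ by compact operators. With $\nu(\tau)=(1+e^{2\pi\tau})^{-1}$, and with $s$ suppressed,
\begin{equation}\label{eq:symbol}
\begin{aligned}
pS_+S_-^*p&=\nu G_+(\tau)+(1-\nu)G_-(\tau)^*\\
&=G_-(\tau)^*\big(1-\nu+\nu\,G_-(\tau)G_+(\tau)\big).
\end{aligned}
\end{equation}
If $\tau\neq0$, then $\nu\ne\frac12$ and this is invertible. At $\tau=0$ and $s=1$, it is invertible exactly when $1+G$ is. This proves the Fredholm criterion.

\step4 It remains to find the winding number of $b_1$. For large $L$, the symbol $b_s(\tau)$ is close to $1$ on the sides $s=0$ and $\tau=\pm L$ of the rectangle $[0,1]\times[-L,L]$. So we may compute the winding number along the whole boundary, oriented so that $\tau$ increases on the side $s=1$. Invertible factors which extend to the rectangle do not contribute, and we can use the last bracket in \eqref{eq:symbol}.

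In this bracket we deform the argument of $G_\pm(\tau)$ to $0$, keeping $\nu(\tau)$ fixed, and then let $L\to\infty$. Invertibility on the boundary is preserved. The loop becomes the path $G_s$, followed by the straight segment from $G$ to $1$. The spectrum along this segment avoids $(-\infty,0]$, so it is homotopic to $e^{\nu\log G}$. The winding number of the resulting loop of unitaries is $\sfl_{-1}(G_s)$.
\end{proof}

\section{Index theory}\label{sec:index}

\subsection{The spectral flow}\label{ss:sf}
In terms of the curvatures $R^E$ and $R^g$, the part of degree four of $\widehat{\mathrm A}\wedge\ch(E)$ is
\[
-\frac1{8\pi^2}\tr(R^E\wedge R^E)+\frac N{192\pi^2}\tr(R^g\wedge R^g).
\]
For two pairs $\nabla^0,\nabla^1$ of connections on $\R\oplus T\Sigma$ and $E$, let $\CS(\nabla^0,\nabla^1)$ be the integral of the corresponding transgression form. Recall that the transgression of $\tr(R\wedge R)$ from $\nabla^0$ to $\nabla^0+b$ is
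\begin{equation}\label{eq:cs}
\tr\big(2b\wedge R^0+b\wedge d^{\nabla^0}b+\tfrac23b^3\big).
\end{equation}
We use the APS theorem \cite{APS} in the following form. For a path of twisted Dirac operators $\mathsf A_t$, $t\in[0,1]$, on a closed spin three-manifold, with invertible endpoints,
\begin{equation}\label{eq:APS}
\sfl(\mathsf A_t)=\tfrac12\big(\eta(\mathsf A_1)-\eta(\mathsf A_0)\big)-\CS(\nabla^0,\nabla^1).
\end{equation}
Here $\sfl$ counts upward crossings of zero. We also use that $\eta$ is conformally invariant.

Let $\nabla_{\pm\infty}$ be the pair formed by the Levi-Civita connection of $h_\pm$, extended trivially to $\R\oplus T\Sigma$, and $\hat\nabla^\pm$. Let $\nabla_{\pm T}$ be the restriction to $\{t=\pm T\}$ of the Levi-Civita connection of $g$ and of $\nabla^E$.

For large $L$, multiply $h(t)-dx^2$ and the twisting connection form of $B(t)$ by $1-\vartheta(r/L)$. The resulting Dirac operators $B_L(t):\Hd\to\cH$ tend to $B(t)$ in norm, uniformly in $t\in\overline\R$. Let $w>0$ be smooth, equal to $1$ for $r\le L$ and to $r$ for large $r$. After multiplication by $w^{-4}$, the metric extends smoothly to the closed manifold $\Sigma\cup\{\infty\}$. On half-densities, its Dirac operator is $\hat B_L(t)=wB_L(t)w$.

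Let $K\in\mathcal F$ and $f\in C_c^\infty$ be supported in $r<L$. A smooth spinor $\varphi$ on $\Sigma\cup\{\infty\}$ is a symbol of order $-3$ as a half-density on the end. Hence
\begin{equation}\label{eq:conf}
(\hat B_L+K)\varphi=f\quad\Longrightarrow\quad w\varphi\in\Hd,\quad(B_L+K)w\varphi=f .
\end{equation}
In particular, $\hat B_L+K$ is invertible if $B_L+K$ is regular.

If $L\le L'\le2L$, then linear interpolation between the two truncations of $B(\pm\infty)$ gives regular operators. By \eqref{eq:APS}, applied with a common $w$, the two eta invariants differ by $O(L^{-2\delta})$. We can therefore define
\[
\eta(A_\pm)=\lim_{L\to\infty}\eta\big(\hat B_L(\pm\infty)\big).
\]

\begin{proposition}\label{prop:sf}
For every $T\ge T_0$,
\[
\begin{aligned}
-\ind(P_0^+,P_0^-)={}&\int_{|t|<T}\widehat{\mathrm A}\wedge\ch(E)-\frac{\eta(A_+)-\eta(A_-)}2\\
&-\CS(\nabla_{+\infty},\nabla_T)+\CS(\nabla_{-\infty},\nabla_{-T}).
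\end{aligned}
\]
\end{proposition}

\begin{proof}
For large $L$, the operator $\hat B_L(t)+K_j$ is invertible on $[t_{j-1},t_j]$, and $\hat B_L(t)$ is invertible for $|t|\ge T_0$. So the spectral flow of $\hat B_L$ over $\overline\R$ is the sum \eqref{eq:jumps}, with $\hat B_L$ in place of $B$.

By \eqref{eq:conf}, the matrix elements of $(\hat B_L(t_j)+K_j)^{-1}$ between fixed elements of $C_c^\infty$ converge to those of $(B(t_j)+K_j)^{-1}$. By Lemma \ref{lem:rank}, the two sums agree term by term for large $L$. Applying \eqref{eq:APS} and letting $L\to\infty$, we get
\[
\ind(P_0^+,P_0^-)=\tfrac12\big(\eta(A_+)-\eta(A_-)\big)-\CS(\nabla_{-\infty},\nabla_{+\infty}).
\]
All the connection forms involved are in $S^{-1-\delta}$, so Stokes' theorem produces no terms at $r=\infty$. It shows that $\CS$ is additive, and that $\CS(\nabla_{-T},\nabla_T)$ is the integral over $\{|t|<T\}$.
\end{proof}

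\subsection{The contribution of null infinity}
Put
\[
\WZ_\pm=\frac1{24\pi^2}\int_{\R^3}\tr(\gamma_\pm^{-1}d\gamma_\pm)^3 .
\]

\begin{lemma}\label{lem:hel}
As $T\to\infty$, $\CS(\nabla_{\pm\infty},\nabla_{\pm T})\to\Hel_\pm+\WZ_\pm$.
\end{lemma}

\begin{proof}
Let $e=r^{-1}+\jp u^{-1}$. In \eqref{eq:cs} we have $b=O(r^{-1})$ and $db=O(r^{-1}e)$. The remainders $h'$ and $a'$, and the connection form and curvature of $\nabla_{\pm\infty}$, contribute $O(\rho^{-\delta}r^{-2}e)$ to the integrand. The integral of this is $O(T^{-\delta}\log T)$, so we discard such terms.

Consider the gauge field first. By \eqref{eq:gauge}, we may take $b=\gamma^{-1}d\gamma$ for $r\le T/2$. Then \eqref{eq:cs} equals $-\frac13\tr b^3$, which gives $\WZ_\pm$. For $r\ge T/2$ we may take $b=a_\pm(u)$. Then $b^3=0$ and $b\wedge db=-du\wedge a_\pm\wedge\partial_ua_\pm$. Since $u$ decreases with $r$, the limit of this part is $\Hel_\pm$.

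For the metric, only $r\ge T/2$ matters. Let $l_\mu=\partial_\mu u$, let $n_{\mu\nu}$ be the Cartesian components of $r\partial_uC_\pm$, and put $n^\mu=n^\mu{}_jdx^j$. Indices are raised with the Minkowski metric. Up to discarded terms, $b^3=0$ and
\[
b^\mu{}_\nu=\tfrac12\big(l_\nu n^\mu-l^\mu n_\nu+n^\mu{}_\nu\,du\big),\qquad db=du\wedge\partial_ub .
\]
The $du$ term of $b$ drops out of $\tr(b\wedge db)$. Each remaining term contains either $l^\mu l_\mu=O(r^{-\delta})$, or a contraction of $l$ with $n$ or $\partial_un$, which is zero. So the metric contributes nothing in the limit.
\end{proof}

\subsection{The eta invariant of the memory}\label{ss:eta}

\begin{lemma}\label{lem:eta}
If $-1$ is not an eigenvalue of $G$, then
\[
\sfl_{-1}(G_s)=\WZ_+-\WZ_--\tfrac12\eta(G).
\]
\end{lemma}

\begin{proof}
For a classical pseudo-differential operator $X$ on $\fh_\pm$, let $\Tr_\pm X$ be the finite part of $\Tr(X|\cD|^{-z})$ at $z=0$. A dot denotes $\partial_s$.

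\step1 If $X$ and $Y$ have order $-1$, then $\Tr_+[X,Y]=0$. Indeed, the relevant trace is that of $X[Y,|\cD|^{-z}]$, which has order $-3-z$ and vanishes at $z=0$.

Locally in $s$, choose a ray near the negative axis which avoids the spectrum of $G_s$, and define $\log G_s$ by Cauchy's formula with this cut. The resolvent of $G_s$ is a scalar plus an operator of order $-1$, so $\partial_s\Tr_+\log G_s=\Tr_+(G_s^{-1}\dot G_s)$. Moving the cut across an eigenvalue changes $\Tr_+\log G_s$ by $\pm2\pi i$ times its multiplicity. Therefore
\[
\sfl_{-1}(G_s)=\frac1{2\pi i}\int_0^1\Tr_+(G_s^{-1}\dot G_s)\,ds-\frac12\eta(G).
\]
By the same trace property, the integrand is the sum of the corresponding expressions for $G_+$ and $G_-$.

\step2 Write $m=m_{+,s}$, $X=\dot mm^{-1}$, $\beta=dm\,m^{-1}$ and $Y=X-FXF$. Then $G_+^{-1}\dot G_+=Fm^{-1}YmF$. By rotation invariance, $\Tr_-Y=\Tr_-X-\Tr_+X=0$. Hence
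\[
\Tr_+(G_+^{-1}\dot G_+)=\operatorname*{f.p.}_{z=0}\Tr_{\fh_-}\Big(Y\big(m|\cD|^{-z}m^{-1}-|\cD|^{-z}\big)\Big).
\]
The operator on the right is $z$ times a holomorphic family of order $-2-z$. So only its leading symbol contributes.

We compute at the north pole. The symbol of $F:\fh_-\to\fh_+$ is $-ie^{-i\arg\xi}$. So $Y=F[F,X]$ has symbol $(\xi_2\partial_1X-\xi_1\partial_2X)|\xi|^{-2}$ on $\fh_-$. The second factor has symbol $-iz|\xi|^{-z-2}\xi\cdot\beta$. Since $\int_{|\xi|>1}\xi_j\xi_k|\xi|^{-z-4}d\xi=\pi\delta_{jk}/z$, we obtain
\[
\frac1{2\pi i}\Tr_+(G_+^{-1}\dot G_+)=-\frac1{8\pi^2}\int_{\Sph}\tr(dX\wedge\beta)=\frac1{8\pi^2}\int_{\Sph}\tr(X\beta\wedge\beta),
\]
where we used $d\beta=\beta\wedge\beta$. The integral of this over $s$ is $\frac1{24\pi^2}\int\tr(X\,ds+\beta)^3=\WZ_+$. For $G_-$ we get $-\WZ_-$, because the antipodal map reverses the orientation of $\Sph$.
\end{proof}

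\begin{proof}[Proof of Theorem \ref{thm:main}]
The Fredholm criterion is part of Theorem \ref{thm:fred}. By Proposition \ref{prop:sf} and Lemma \ref{lem:hel}, the integral over $M$ exists, and
\[
\begin{aligned}
-\ind(P_0^+,P_0^-)={}&\int_M\widehat{\mathrm A}\wedge\ch(E)-\frac{\eta(A_+)-\eta(A_-)}2\\
&-(\Hel_+-\Hel_-)-(\WZ_+-\WZ_-).
\end{aligned}
\]
Insert this and Lemma \ref{lem:eta} into Theorem \ref{thm:fred}. The terms $\WZ_\pm$, which depend on the chosen homotopies, cancel.
\end{proof}

\appendix
\section{Abstract perturbation theory}

\begin{lemma}\label{lem:fc}
Let $X,Y$ be self-adjoint. For $f$ in a bounded subset of $C_c^\infty(\R)$,
\[
\|f(X/\lambda)-f(Y/\lambda)\|\lesssim d_\lambda(X,Y).
\]
If $X-Y$ is bounded, then $\|f_0(X)-f_0(Y)\|\lesssim\|X-Y\|$. In both cases the difference is compact if the resolvents differ by a compact operator.
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. The first case follows from the Helffer--Sj\"ostrand formula and the identity
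\[
(X-z)^{-1}-(Y-z)^{-1}=\frac{X-i}{X-z}\Big((X-i)^{-1}-(Y-i)^{-1}\Big)\frac{Y-i}{Y-z}.
\]
The second follows from $f_0(x)=\frac1\pi\int_0^\infty\sum_\pm(x\pm i\jp\mu)^{-1}d\mu$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $J$ be an invertible Hermitian $n\times n$ matrix, and let $Q:\C^n\to\cH$ be injective. Suppose that $X$ and $X'=X+QJQ^*$ are self-adjoint and injective, and that their ranges contain $\Ran Q$. Then $P(X')-P(X)$ is trace class, and $M_X=J^{-1}+Q^*X^{-1}Q$ is invertible.

If $Y$ satisfies the same assumptions and the segment from $M_X$ to $M_Y$ consists of invertible matrices, then
\[
\ind(P(X'),P(X))=\ind(P(Y'),P(Y)).
\]
\end{lemma}

\begin{proof}
We have $X'X^{-1}Q=QJM_X$, so $M_X$ is invertible. Let $R$ and $R'$ be the resolvents of $X$ and $X'$ at $i\lambda$, for real $\lambda\ne0$. By the assumption on the ranges, $\|RQ\|+\|R'Q\|\lesssim\jp\lambda^{-1}$. So
\[
P(X')-P(X)=\frac1{2\pi}\int_\R(R'-R)\,d\lambda
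\]
converges in trace norm. With $M_X(\lambda)=J^{-1}+Q^*RQ$, the resolvent identity gives $\Tr(R'-R)=i\partial_\lambda\log\det M_X(\lambda)$. Thus the index is minus the winding number of $\det M_X(\lambda)$.

The function $M_X(\lambda)$ is continuous on $\overline\R$. It equals $M_X$ at $0$ and $J^{-1}$ at $\pm\infty$. At other points its imaginary part is definite, with the sign of $\lambda$. The same holds for $Y$, so the linear homotopy from $M_X(\lambda)$ to $M_Y(\lambda)$ is through invertible matrices.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S.~Alinhac. The null condition for quasilinear wave equations in two space dimensions I. \emph{Invent. Math.} 145 (2001).
\bibitem{Amar} S.~Amar. Feynman propagators on exponentially decaying perturbations of stationary spacetimes with compact Cauchy surface. arXiv:2611.04133.
\bibitem{ALNV} B.~Ammann, R.~Lauter, V.~Nistor, A.~Vasy. Complex powers and non-compact manifolds. \emph{Comm. Partial Differential Equations} 29 (2004).
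\bibitem{APS} M.~F. Atiyah, V.~K. Patodi, I.~M. Singer. Spectral asymmetry and Riemannian geometry I--III. \emph{Math. Proc. Cambridge Philos. Soc.} 77 (1975), 78 (1975), 79 (1976).
\bibitem{ASS} J.~Avron, R.~Seiler, B.~Simon. The index of a pair of projections. \emph{J. Funct. Anal.} 120 (1994).
\bibitem{BGM} C.~B\"ar, P.~Gauduchon, A.~Moroianu. Generalized cylinders in semi-Riemannian and spin geometry. \emph{Math. Z.} 249 (2005).
\bibitem{BS2} C.~B\"ar, A.~Strohmaier. A rigorous geometric derivation of the chiral anomaly in curved backgrounds. \emph{Comm. Math. Phys.} 347 (2016).
\bibitem{BS} C.~B\"ar, A.~Strohmaier. An index theorem for Lorentzian manifolds with compact spacelike Cauchy boundary. \emph{Amer. J. Math.} 141 (2019).
\bibitem{BS3} C.~B\"ar, A.~Strohmaier. Local index theory for Lorentzian manifolds. arXiv:2012.01364.
\bibitem{BG} J.-P. Bourguignon, P.~Gauduchon. Spineurs, op\'erateurs de Dirac et variations de m\'etriques. \emph{Comm. Math. Phys.} 144 (1992).
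\bibitem{Brav} M.~Braverman. An index of strongly Callias operators on Lorentzian manifolds with non-compact boundary. \emph{Math. Z.} 294 (2020).
\bibitem{BH} U.~Bunke, T.~Hirschmann. The index of the scattering operator on the positive spectral subspace. \emph{Comm. Math. Phys.} 148 (1992).
\bibitem{CPS} Y.~Choquet-Bruhat, S.~M. Paneitz, I.~E. Segal. The Yang--Mills equations on the universal cosmos. \emph{J. Funct. Anal.} 53 (1983).
\bibitem{Christ} N.~H. Christ. Conservation-law violation at high energy by anomalies. \emph{Phys. Rev. D} 21 (1980).
\bibitem{Dam} O.~Damaschke. Atiyah--Singer Dirac operator on spacetimes with non-compact Cauchy hypersurface. arXiv:2107.08532.
\bibitem{DVW} N.~V. Dang, A.~Vasy, M.~Wrochna. Dirac operators and local invariants on perturbations of Minkowski space. arXiv:2412.12714.
\bibitem{dR} A.~del R\'io. Chiral anomalies induced by gravitational waves. arXiv:2106.08350.
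\bibitem{dRA} A.~del R\'io, I.~Agullo. Chiral fermion anomaly as a memory effect. arXiv:2308.06330.
\bibitem{DG} J.~Derezi\'nski, C.~G\'erard. \emph{Scattering Theory of Classical and Quantum $N$-Particle Systems}. Springer, 1997.
\bibitem{FKS} E.~Farhi, V.~V. Khoze, R.~Singleton. Minkowski space non-Abelian classical solutions with non-integer winding number change. arXiv:hep-ph/9212239.
\bibitem{GHV} J.~Gell-Redman, N.~Haber, A.~Vasy. The Feynman propagator on perturbations of Minkowski space. \emph{Comm. Math. Phys.} 342 (2016).
\bibitem{GS} C.~G\'erard, T.~Stoskopf. Hadamard states for quantized Dirac fields on Lorentzian manifolds of bounded geometry. arXiv:2108.11630.
\bibitem{GK} I.~C. Gohberg, M.~G. Krein. Systems of integral equations on a half line with kernels depending on the difference of arguments. \emph{Amer. Math. Soc. Transl.} (2) 14 (1960).
\bibitem{IR} O.~Islam, L.~Ronge. A Lorentzian equivariant index theorem. arXiv:2602.16547.
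\bibitem{KR} J.~Kellendonk, S.~Richard. Levinson's theorem for Schr\"odinger operators with point interaction: a topological approach. \emph{J. Phys. A} 39 (2006).
\bibitem{Khoze} V.~V. Khoze. Fermion number violation in the background of a gauge field in Minkowski space. arXiv:hep-ph/9502342.
\bibitem{KL} F.~R. Klinkhamer, Y.~J. Lee. Spectral flow of chiral fermions in nondissipative Yang--Mills gauge field backgrounds. arXiv:hep-th/0104096.
\bibitem{LP} P.~D. Lax, R.~S. Phillips. \emph{Scattering Theory}. Academic Press, 1967.
\bibitem{LZ} J.~Long, X.-H. Zhou. Reduction of topological invariants on null hypersurfaces. arXiv:2509.06073.
\bibitem{Mat} T.~Matsui. The index of scattering operators of Dirac equations I, II. \emph{Comm. Math. Phys.} 110 (1987); \emph{J. Funct. Anal.} 94 (1990).
\bibitem{MN} R.~Melrose, V.~Nistor. Homology of pseudodifferential operators I. Manifolds with boundary. arXiv:funct-an/9606005.
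\bibitem{PRS} M.~Pate, A.-M. Raclariu, A.~Strominger. Color memory: a Yang--Mills analog of gravitational wave memory. \emph{Phys. Rev. Lett.} 119 (2017).
\bibitem{Push} A.~Pushnitski. The Birman--Schwinger principle on the essential spectrum. \emph{J. Funct. Anal.} 261 (2011).
\bibitem{SW} D.~Shen, M.~Wrochna. An index theorem on asymptotically static spacetimes with compact Cauchy surface. arXiv:2104.02816.
\end{thebibliography}

\end{document}
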